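\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\oL}{\otimes^{\mathbb{L}}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Mult}{\mathrm{Mult}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\syn}{\mathrm{syn}}
\newcommand{\fppf}{\mathrm{fppf}}
\newcommand{\h}{\mathrm{H}}
\newcommand{\uG}{\underline{\Gamma}}
\newcommand{\bS}{\mathbf{S}}
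\newcommand{\bM}{\mathbf{M}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\pic}{\mathcal{P}}
\newcommand{\qic}{\mathcal{Q}}
\newcommand{\gic}{\mathcal{G}}
\newcommand{\fg}{\mathfrak{g}}

\begin{document}

\title[Multiextensions and non-abelian Dieudonn\'e theory]
{Multiextensions of finite flat Picard stacks\\ and\\ non-abelian Dieudonn\'e theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be any ring in which the prime $p$ is nilpotent. We extend prismatic Dieudonn\'e theory over $R$ to non-commutative group schemes and to higher stacks. Finite locally free group schemes of $p$-power order and nilpotency class less than $p$ are classified by Lie algebras in $F$-gauges. So are pointed simply connected stacks with finite flat homotopy sheaves, in a range of degrees which grows linearly with $p$. In particular we classify all finite locally free group schemes of order dividing $p^p$ over a $p$-adically complete ring without $p$-torsion. The proof rests on the computation, in degrees at most $2p-3$, of the groups $\Ext^i(P_1\oL\cdots\oL P_r,G)$ which govern biextensions and multiextensions.
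\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $P$, $Q$ and $G$ be abelian sheaves on a site. By a theorem of Grothendieck (\cite{SGA7} Expos\'e VII), biextensions of $(P,Q)$ by $G$ are governed by the groups
\begin{equation}\label{intro:ext}
\Ext^i(P\oL Q,G),
\end{equation}
and in \cite{Be} Bertolin carries this interpretation over to strictly commutative Picard stacks. It remains to compute these groups. They matter beyond the commutative theory, since commutators in a nilpotent group and Whitehead products in a homotopy type are multilinear operations. Here we compute the groups (\ref{intro:ext}) in low degrees, with any number of factors, for finite flat group schemes. We then use the result to classify non-commutative objects by linear algebra.

Let $p$ be a prime, let $R$ be a ring in which $p$ is nilpotent, and let $\bS$ be the fppf site of $R$. A \textbf{finite flat $p$-group} is a finite locally free group scheme of $p$-power order, not necessarily commutative. An $F$-gauge is a quasi-coherent complex on the syntomification $R^\syn$ of Drinfeld and Bhatt--Lurie. Denote by $\bM$ the category of perfect $F$-gauges which have Tor-amplitude in $[-1,0]$, have Hodge--Tate weights in $\{0,1\}$, and are killed by a power of $p$. Building on \cite{ALB,Mo,GM}, Madapusi and Mondal \cite{MM} prove that
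\[
\cM\longmapsto \uG(\cM)=\big(T\mapsto \h^0(T^\syn,\cM)\big)
\]
is an equivalence between $\bM$ and the category of \emph{commutative} finite flat $p$-groups.

For $a\le b$, let $\bM_{[a,b]}$ consist of the $F$-gauges $\cF$ admitting a filtration
\[
0=\cF_{b+1}\longrightarrow\cF_b\longrightarrow\cdots\longrightarrow\cF_a=\cF
\quad\text{with}\quad \cF_i/\cF_{i+1}\cong\cM_i[i],\quad \cM_i\in\bM .
\]
A Lie algebra of class $<p$ in $\bM$ is an object $\fg$ of $\bM$ with a Lie bracket $\fg\otimes\fg\to\fg$ for which all brackets of length $p$ vanish. In $\bM_{[a,b]}$ the same notion is understood up to coherent homotopy (Definition \ref{def:lie}). We write $\exp$ for the group defined on a Lie $\Zp$-algebra of class $<p$ by the Campbell--Hausdorff formula. Our main result is

\begin{thm}\label{mainthm}
Let $R$ be a ring in which $p$ is nilpotent.

(a) The functor
\[
\fg\longmapsto\big(T\mapsto\exp \h^0(T^\syn,\fg)\big)
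\]
is an equivalence between the category of Lie algebras of class $<p$ in $\bM$ and the category of finite flat $p$-groups over $R$ of nilpotency class $<p$.

(b) Let $m\ge1$ and $0\le n<\min\{m(p-1),\,2p-3\}$. The $\infty$-category of Lie algebras of class $<p$ in $\bM_{[m,m+n]}$ is equivalent to the $\infty$-category of pointed $m$-connected $(m+n+1)$-stacks on $\bS$ whose homotopy sheaves are finite flat $p$-groups. If $\fg$ has graded pieces $\cM_i[i]$, the corresponding stack has $\pi_{i+1}=\uG(\cM_i)$.

(c) Let $\cM_1,\dots,\cM_r,\cN$ be objects of $\bM$, with $r\ge 1$, and put $P_j=\uG(\cM_j)$ and $G=\uG(\cN)$. The canonical homomorphism
\[
\Ext^i_{R^\syn}(\cM_1\otimes\cdots\otimes\cM_r,\cN)\longrightarrow
\Ext^i_{\bS}(P_1\oL\cdots\oL P_r,G)
\]
is bijective for $i\le 2p-3$ and injective for $i=2p-2$.
\end{thm}

The functors commute with base change. So, by gluing and passing to the limit, (a) holds over any $p$-adic formal scheme. This gives

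\begin{cor}\label{maincor}
Let $R$ be a $p$-adically complete ring without $p$-torsion. Every finite locally free group scheme over $R$ of order dividing $p^p$ comes from a Lie algebra of class $<p$ in $\bM$, and homomorphisms between such group schemes correspond bijectively to homomorphisms of Lie algebras.
\end{cor}

For odd $p$, part (c) computes Bertolin's three groups of biextensions for Picard stacks with finite flat homotopy sheaves (Corollary \ref{cor:biext}), and part (b) with $m=n=1$ classifies braided gr-stacks with finite flat homotopy sheaves. We obtain nothing about groups of class $\ge p$ or about non-nilpotent groups. In particular (a) is new only for odd $p$.

Group schemes of order $p$ were classified by Tate and Oort \cite{TO}. Mumford \cite{Mu} and Zink \cite{Zi} describe biextensions of formal groups by bilinear forms. Over a perfect field, multilinear morphisms are described in terms of Dieudonn\'e modules by Goerss \cite{Go} and by Pink and Hedayatzadeh (see \cite{He}). Over such a field (a) is essentially their description combined with Lazard's correspondence \cite{La}, and Dieudonn\'e modules with a Lie bracket are used by D'Addezio and van Hoften \cite{DH}. Over a general base, multilinear statements do not follow formally from the linear equivalence of \cite{MM}: the sheaf of homomorphisms between two finite flat groups need not be flat, and $\bM$ is not stable under tensor products. The method of computing Ext groups through a canonical resolution, and the role of the degree $2p-2$, are due to Breen \cite{Br1,Br2,Br3}. The reduction to abelian schemes follows \cite{BBM}. Part (b) is an algebro-geometric counterpart of the Lie models of Quillen \cite{Qu} and Dwyer \cite{Dw}, and its topological ingredient (Proposition \ref{prop:spaces}) is a variant of their results.

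Section 1 states the results on $F$-gauges that we use. In Sections 2 and 3 we compute, in low degrees, the $F$-gauge cohomology of the Breen--Deligne resolution of an abelian scheme. We deduce (c) in Section 4 and apply it to Picard stacks in Section 5. In Section 6 we transport Lie structures between $F$-gauges and sheaves, and in Section 7 we prove (a). Section 8 compares Lie algebras with homotopy types, and Section 9 concludes the proof of (b).

\section*{Notation}

The objects of $\bS$ are the $R$-schemes of finite presentation. We denote by $\cD(\bS)$ and $\cD^{\mathrm{pre}}(\bS)$ the derived $\infty$-categories of abelian sheaves and of abelian presheaves on $\bS$. Upper indices are cohomological and lower indices are homological, so $\h_i=\h^{-i}$. A complex is \textbf{in degrees $\ge a$} if $\h^i=0$ for $i<a$. From now on all tensor products of complexes are derived, and $K/p^j$ is the cone of $p^j$ on $K$. An \textbf{$n$-stack} is a sheaf of $n$-truncated spaces. A group scheme $G$ is \textbf{of class $<p$} if all commutators of length $p$ are trivial in all the groups $G(T)$. The letter $k$ always denotes an algebraically closed field of characteristic $p$.

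\section{The category of $F$-gauges}

We refer to \cite{Bh,GM} for the derived $p$-adic formal stack $T^\syn$ attached to a scheme $T$. It is obtained from the filtered prismatization $T^{\cN}$ by gluing two open substacks. We have
\[
k^{\cN}=\big[\mathrm{Spf}\,\big(W(k)[u,t]/(ut-p)\big)\big/\GG_m\big].
\]
Let $\cF$ be a perfect $F$-gauge over $R$. Its \textbf{Hodge fibre} $\Hdg_k(\cF)$ at a homomorphism $R\to k$ is its pull-back to the point $u=t=0$ of $k^\cN$. This is a graded complex of $k$-vector spaces. The degrees which occur in these gradings are the \textbf{Hodge--Tate weights} of $\cF$, normalized so that the Breuil--Kisin twist $\cO\{1\}$ has weight $1$.

For any $F$-gauge $\cF$, let $\Gamma(\cF)\in\cD^{\mathrm{pre}}(\bS)$ be the presheaf $T\mapsto\RG(T^\syn,\cF)$, and let $\uG(\cF)\in\cD(\bS)$ be its sheafification. Both functors are exact and lax symmetric monoidal. Let $\bV$ be the category of vector bundles on $R^\syn$ with Hodge--Tate weights in $\{0,1\}$. We use the following results.

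\begin{itemize}
\item[(F1)] (\cite{MM} Theorems A and B.) The functor $\uG$ is an equivalence from $\bM$ to the category of commutative finite flat $p$-groups. For $\cM\in\bM$ we have $\Gamma(\cM)=\RG_\fppf(-,\uG(\cM))$. Cartier duality corresponds to $\cM\mapsto\cM^\vee[1]\{1\}$.

\item[(F2)] (\cite{GM} Theorem A.) The functor $\cV\mapsto(\uG(\cV/p^j))_j$ is an equivalence from $\bV$ to the category of $p$-divisible groups.

\item[(F3)] (\cite{GM} Theorem F.) Let $\cF$ be a perfect complex on $R^\syn\otimes\FF_p$ with Tor-amplitude in $[0,\infty)$ and Hodge--Tate weights $\le1$. Then $C\mapsto\tau^{\le0}\RG(C^\syn\otimes\FF_p,\cF)$ is represented by a derived algebraic $0$-stack over $R$. In particular its value on an ordinary ring is discrete.

\item[(F4)] (\cite{MM}, proof of Theorem C; see also \cite{Bh} Chapters 3 and 4, and \cite{Pe}.) If $X$ is smooth and proper over $R$, the direct image $\cH(X)$ of $\cO$ along $X^\syn\to R^\syn$ is perfect and commutes with base change. Its Hodge fibre is the Hodge cohomology algebra $\bigoplus_j\RG(X_k,\Omega^j)[-j]$, with the $j$-th summand in weight $-j$.
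\end{itemize}

\begin{lem}\label{lem:nak}
Let $\cF$ be a perfect $F$-gauge and $i$ an integer. If $\h^i$ vanishes on all Hodge fibres of $\cF$, it vanishes on the fibre of $\cF$ at every geometric point of $R^\syn$. In particular, if the Hodge fibres are in degrees $\ge a$ then $\cF$ has Tor-amplitude in $[a,\infty)$, and if they are zero then $\cF=0$.
\end{lem}

\begin{proof}
A $k$-point of $R^\cN$ consists of a $k$-point $y$ of $\ZZ_p^\cN$ and a homomorphism from $R$ to the value at $y$ of the ring stack $\GG_a^\cN$. This value is isomorphic to $W(k)/p=k$. Hence the point comes from $k^\cN$ through some homomorphism $R\to k$. Every point of $k^\cN$ specializes to $u=t=0$, and we conclude by semicontinuity.
\end{proof}

\begin{lem}\label{lem:coconn}
Let $\cF$ be a perfect $F$-gauge which is killed by a power of $p$, has Hodge--Tate weights $\le1$, and has Hodge fibres in degrees $\ge a$. Then $\RG(R^\syn,\cF)$ is in degrees $\ge a+1$.
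\end{lem}

\begin{proof}
We may assume $a=0$. Put $K=\RG(R^\syn,\cF)$. By Lemma \ref{lem:nak} and (F3), the complex $K/p$ is in degrees $\ge0$. So $p$ is injective on $\h^i(K)$ for $i\le0$. It is also nilpotent there, and therefore these groups vanish.
\end{proof}

\section{The canonical resolution and its cohomology}

By a theorem of Deligne (\cite{Sc} Theorem 4.5), every abelian group $M$ has a resolution $C_\bullet(M)\to M$, functorial in $M$, whose terms are finite sums
\[
C_s(M)=\bigoplus_{j}\ZZ[M^{a_{sj}}]
\]
with exponents $a_{sj}$ independent of $M$. By functoriality, the differentials are integral combinations of maps given by integer matrices, and the resolution applies to abelian presheaves. We fix such a resolution. It replaces the partial resolution used in \cite{SGA7} and \cite{Be}.

Let $\mathbf{F}$ be the category of all functors from finitely generated free abelian groups to abelian groups, and let $I\in\mathbf{F}$ be the inclusion functor. By Yoneda's lemma, $M\mapsto\ZZ[M^a]$ is projective in $\mathbf{F}$ and corepresents evaluation at $\ZZ^a$. Hence $C_\bullet$ is a projective resolution of $I$. For $\Phi\in\mathbf{F}$, the groups $\Ext^s_{\mathbf F}(I,\Phi)$ are therefore the cohomology groups of the complex with terms $\bigoplus_j\Phi(\ZZ^{a_{sj}})$.

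\begin{lem}\label{lem:functor}
Let $H$ be a finite-dimensional $k$-vector space and let $\Phi^t(M)=\bigwedge^t_k(H\otimes M)$. Then $\Hom_{\mathbf F}(I,\Phi^1)=H$, and $\Ext^s_{\mathbf F}(I,\Phi^t)=0$ for all other pairs $(s,t)$ with $s+t\le2p-2$.
\end{lem}

\begin{proof}
For $t=0$ the complex is $\Hom(C_\bullet(0),k)$, which is acyclic. For $t=1$ we get the Mac Lane cohomology of $\ZZ$ with coefficients in $H$. It is $H$ in degree $0$ and vanishes for $0<s<2p-1$ (see \cite{FP}).

Let $t\ge2$. We use Pirashvili's vanishing lemma: if $\Phi$ and $\Phi'$ are functors to $k$-vector spaces with $\Phi(0)=\Phi'(0)=0$, then $\Ext^*_{\mathbf F}(I,\Phi\otimes_k\Phi')=0$. (Put $B(M,M')=\Phi(M)\otimes_k\Phi'(M')$. The adjunction between sum and diagonal and the additivity of $I$ identify this group with $\Ext^*(I,B(-,0))\oplus\Ext^*(I,B(0,-))$.)

If $t<p$, then $\Phi^t$ is a direct summand of a $t$-fold tensor power, so all its Ext groups vanish. Suppose $t\ge p$. After choosing a basis of $H$, the vanishing lemma reduces us to $H=k$. In the exact Koszul complex
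\[
\textstyle 0\to\bigwedge^t\to\bigwedge^{t-1}\otimes\,\mathrm{Sym}^1\to\cdots\to\bigwedge^1\otimes\,\mathrm{Sym}^{t-1}\to\mathrm{Sym}^t\to0
\]
the $t-1$ middle terms have no Ext groups. Thus $\Ext^s(I,\Phi^t)=\Ext^{s-t+1}(I,\mathrm{Sym}^t)$. If this group is non-zero then $s\ge t-1$, and so $s+t\ge2p-1$.
\end{proof}

\section{The $F$-gauge of the canonical resolution of an abelian scheme}

Let $\cK$ be the smallest full stable subcategory of $\cD^{\mathrm{pre}}(\bS)$ containing the presheaves $\ZZ[X]$ with $X$ smooth and proper over $R$. It is closed under tensor products.

\begin{lem}\label{lem:h}
There is an exact functor $\sh$ from $\cK$ to perfect $F$-gauges, with natural maps $K\to\Gamma(\sh K)$ which induce isomorphisms
\[
\RHom(\sh K,\cF)\cong\RHom(K,\Gamma(\cF))
\]
for all perfect $\cF$. It commutes with base change. The map $\sh(K\otimes K')\to\sh K\otimes\sh K'$ given by the lax monoidal structure of $\Gamma$ is an isomorphism.
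\end{lem}

\begin{proof}
By the projection formula,
\[
\RHom(\ZZ[X],\Gamma(\cF))=\RG(X^\syn,\cF)=\RHom(\cH(X)^\vee,\cF).
\]
The objects $K$ for which $\RHom(K,\Gamma(-))$ is corepresentable by a perfect $F$-gauge form a stable subcategory. So $\sh$ exists, and $\sh(\ZZ[X])=\cH(X)^\vee$. The other two assertions can be checked on the generators. Base change is part of (F4). The last map is dual to the K\"unneth map $\cH(X)\otimes\cH(X')\to\cH(X\times X')$. This is an isomorphism on Hodge fibres, hence an isomorphism by Lemma \ref{lem:nak}.
\end{proof}

Let $A$ be an abelian scheme over $R$, and let $\cV\in\bV$ correspond to $A[p^\infty]$. In $\cD(\bS)$ we have $A[-1]/p^j=A[p^j]$. By (F1),
\[
\Gamma(\cV)=\mathrm{R}\!\varprojlim_j\Gamma(\cV/p^j)=\mathrm{R}\!\varprojlim_j\RG_\fppf(-,A[p^j])
\]
is the derived $p$-completion of $\RG_\fppf(-,A)[-1]$. We get a map in $\cD^{\mathrm{pre}}(\bS)$, natural in $A$,
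\begin{equation}\label{eq:delta}
\delta_A:A[-1]\longrightarrow\Gamma(\cV),
\end{equation}
which becomes an isomorphism after reduction modulo $p$ and sheafification.

For $N\ge2p$ put
\[
L_N(A)=\big[C_N(A)\to\cdots\to C_0(A)\big][-1]\in\cK .
\]
The cone of $L_N(A)\to A[-1]$ is concentrated in degree $-N$. Composing with $\delta_A$ and applying Lemma \ref{lem:h}, we obtain
\[
\theta_A:\sh(L_N(A))\longrightarrow\cV .
\]

\begin{prop}\label{prop:abelian}
The cone of the dual map $\theta_A^\vee:\cV^\vee\to\sh(L_N(A))^\vee$ has Hodge--Tate weights $\le0$, and its Hodge fibres are in degrees $\ge2p-2$.
\end{prop}

\begin{proof}
The construction of $\theta_A$ commutes with base change, so we may assume $R=k$. Put $\cE=\sh(L_N(A))^\vee$. Both $\cV^\vee$ and $\cE$ have weights $\le0$, the latter by (F4).

I) \emph{The Hodge fibre of $\cE$.} Let $H=\h^1(A,\cO)\oplus\h^0(A,\Omega^1)$. The Hodge cohomology of $A^a=\Hom(\ZZ^a,A)$ in total degree $t$ is $\bigwedge^t(H\otimes\ZZ^a)$, functorially in $\ZZ^a$. The stupid filtration of $L_N(A)$ therefore gives a spectral sequence
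\[
\mathrm{E}_1^{s,t}=\bigoplus_j\Phi^t(\ZZ^{a_{sj}})\Longrightarrow\h^{s+t-1}(\Hdg_k(\cE))\qquad(0\le s\le N),
\]
with $\mathrm{E}_2^{s,t}=\Ext^s_{\mathbf F}(I,\Phi^t)$ for $s<N$. By Lemma \ref{lem:functor}, the only cohomology of $\Hdg_k(\cE)$ in degrees $<2p-2$ is $H$, placed in degree $0$.

By Lemma \ref{lem:nak}, no fibre of $\cE$ has cohomology in a non-zero degree $<2p-2$. This includes degree $1$. Hence $\cE$ is locally the direct sum of a vector bundle and a complex of Tor-amplitude in $[2p-2,\infty)$. So $\cW=\tau^{\le0}\cE$ is a vector bundle, and the cone of $\cW\to\cE$ has Tor-amplitude in $[2p-2,\infty)$. The Hodge fibre of $\cW$ is $H$, of weights $0$ and $-1$. Therefore $\cW^\vee$ belongs to $\bV$.

II) \emph{Identification of $\cW$.} The formal stack $k^\syn$ is classical, so every map from a vector bundle to $\cE$ factors uniquely through $\cW$. In particular $\theta_A$ factors through a map $\theta':\cW^\vee\to\cV$. It remains to show that $\theta'$ is an isomorphism.

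Let $\cV'\in\bV$ correspond to a $p$-divisible group $B$. As $\Gamma(\cV')$ is in degrees $\ge0$, we have
\begin{align*}
\Hom(\cW^\vee,\cV')&=\Hom(\sh(L_N(A)),\cV')=\Hom(A[-1],\Gamma(\cV'))\\
&=\varprojlim_j\Ext^1_\bS(A,B[p^j])=\varprojlim_j\Hom(A[p^j],B[p^j]).
\end{align*}
The second line uses $\Hom(A,B[p^j])=0$ and the Kummer sequence of $A$. By the definition of $\delta_A$, this identification sends $f\circ\theta'$, for $f\in\Hom(\cV,\cV')$, to the homomorphism $A[p^\infty]\to B$ induced by $f$. By (F2), composition with $\theta'$ is thus a bijection $\Hom(\cV,\cV')\to\Hom(\cW^\vee,\cV')$. Yoneda's lemma in $\bV$ shows that $\theta'$ is an isomorphism.
\end{proof}

\section{Proof of Theorem 0.1 (c)}

Fix $\cN\in\bM$ and put $G=\uG(\cN)$. For perfect $F$-gauges $\cF_1,\dots,\cF_r$, the lax monoidal structure of $\uG$ gives a map
\begin{equation}\label{eq:c}
c:\RHom(\cF_1\otimes\cdots\otimes\cF_r,\cN)\longrightarrow\RHom\big(\uG(\cF_1)\otimes\cdots\otimes\uG(\cF_r),G\big).
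\end{equation}
Let $K(\cF_1,\dots,\cF_r)$ be its cone. It is contravariant and exact in each variable. We have to show that $K(\cM_1,\dots,\cM_r)$ is in degrees $\ge2p-2$.

I) \emph{Abelian schemes.} Let $\cV_1,\dots,\cV_r\in\bV$ come from abelian schemes $A_1,\dots,A_r$. We show that $K(\cV_1,\dots,\cV_r)$ is in degrees $\ge2p-2$.

After sheafification, $p$ is invertible on the cone of each map (\ref{eq:delta}), whereas $G$ is killed by a power of $p$. By (F1), the target of $c$ is therefore $\RHom(\bigotimes_jA_j[-1],\Gamma(\cN))$, computed in presheaves. Take $N=2p+r$. The cone of $\bigotimes_jL_N(A_j)\to\bigotimes_jA_j[-1]$ has no cohomology above degree $-N+r-1$, and $\Gamma(\cN)$ is in degrees $\ge0$. So the cone of
\[
\rho:\RHom\Big(\bigotimes_jA_j[-1],\Gamma(\cN)\Big)\longrightarrow\RHom\Big(\bigotimes_jL_N(A_j),\Gamma(\cN)\Big)
\]
is in degrees $\ge2p$. It suffices to show that the cone of $\rho\circ c$ is in degrees $\ge2p-2$.

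By Lemma \ref{lem:h}, $\rho\circ c$ is obtained by applying $\RHom(-,\cN)$ to $\theta_{A_1}\otimes\cdots\otimes\theta_{A_r}$. Its cone is therefore $\RG(R^\syn,\cC\otimes\cN)$, where $\cC$ is the cone of $\bigotimes_j\theta_{A_j}^\vee$. Now $\cC$ is a successive extension of $r$ tensor products. In each of them one factor is the cone of some $\theta_{A_j}^\vee$, and the other factors are of the form $\cV_i^\vee$ or $\sh(L_N(A_i))^\vee$. By Proposition \ref{prop:abelian}, all these factors have weights $\le0$. The first has Hodge fibres in degrees $\ge2p-2$, and the others have Hodge fibres in degrees $\ge0$.

Hence $\cC\otimes\cN$ has weights $\le1$ and Hodge fibres in degrees $\ge2p-3$. It is killed by a power of $p$. By Lemma \ref{lem:coconn}, $\RG(R^\syn,\cC\otimes\cN)$ is in degrees $\ge2p-2$.

II) \emph{Finite flat groups.} Both sides of (\ref{eq:c}) satisfy Zariski descent on $\mathrm{Spec}\,R$, and complexes in degrees $\ge2p-2$ are stable under limits. So the assertion is local. By Raynaud's theorem (\cite{BBM} Th\'eor\`eme 3.1.1), we may assume that each $P_j$ is the kernel of an isogeny $A_j\to A'_j$ of abelian schemes.

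Let $\cM'_j$ be the cone of the induced map $\cV_j\to\cV'_j$. This map has an inverse up to a power of $p$, so $\cM'_j$ belongs to $\bM$. In $\cD(\bS)$, the cone of $A_j[-1]\to A'_j[-1]$ is $P_j$. The maps (\ref{eq:delta}) thus induce a map $P_j\to\uG(\cM'_j)$ which is an isomorphism modulo $p$. Both sides are killed by a power of $p$, so it is an isomorphism, and $\cM'_j\cong\cM_j$ by (F1).

It follows that $K(\cM_1,\dots,\cM_r)$ is an iterated fibre of the $2^r$ complexes obtained by replacing each $\cM_j$ by $\cV_j$ or $\cV'_j$. These are in degrees $\ge2p-2$ by I), and so is their iterated fibre. \qed

\section{Description of Picard stacks and biextensions in terms of $F$-gauges}

Denote by $\cD_{[a,b]}$ the full subcategory of $\cD(\bS)$ consisting of the complexes whose sheaves $\h_i$ are finite flat $p$-groups for $a\le i\le b$ and vanish otherwise. The functor $\uG$ sends $\bM_{[a,b]}$ to $\cD_{[a,b]}$.

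\begin{prop}\label{prop:complexes}
Let $a\ge0$ and $0\le n\le2p-4$.

(i) For $r\ge1$ and $\cF_1,\dots,\cF_r,\cF\in\bM_{[a,a+n]}$, the map
\[
\Ext^i(\cF_1\otimes\cdots\otimes\cF_r,\cF)\longrightarrow\Ext^i\big(\uG(\cF_1)\otimes\cdots\otimes\uG(\cF_r),\uG(\cF)\big)
\]
is bijective for all $i\le1$.

(ii) The functor $\uG:\bM_{[a,a+n]}\to\cD_{[a,a+n]}$ is an equivalence of $\infty$-categories.
\end{prop}

\begin{proof}
(i) The cone of the map on $\RHom$ is a successive extension of the corresponding cones for $\cF_j=\cM_j[i_j]$ and $\cF=\cN[i]$, with $a\le i,i_j\le a+n$. By Theorem \ref{mainthm} (c), these are in degrees at least
\[
2p-2-i+\sum_j i_j\ \ge\ 2p-2-n\ \ge\ 2 .
\]

(ii) Full faithfulness is the case $r=1$ of (i). We prove essential surjectivity by induction on $n$, the case $n=0$ being (F1). Put $b=a+n$. An object $K$ of $\cD_{[a,b]}$ is the fibre of a map $K'\to\h_b(K)[b+1]$ with $K'\in\cD_{[a,b-1]}$. Write $K'=\uG(\cF')$ and $\h_b(K)=\uG(\cM)$. By (i) with $i=1$, the map comes from a map $\cF'\to\cM[b+1]$. The fibre of the latter lies in $\bM_{[a,b]}$ and has image $K$.
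\end{proof}

By Deligne's dictionary, $\cD_{[0,1]}$ is the 2-category of strictly commutative Picard $\bS$-stacks whose sheaves $\pi_0$ and $\pi_1$ are finite flat $p$-groups. We call these stacks \textbf{finite flat}, and write $[\pic]$ for the complex attached to $\pic$. Taking $a=0$ and $n=1$ we get

\begin{cor}\label{cor:biext}
Let $p$ be odd. There is an equivalence $\pic\mapsto\cM(\pic)$ from finite flat strictly commutative Picard $\bS$-stacks to $\bM_{[0,1]}$, and
\[
\Ext^i\big([\pic]\otimes[\qic],[\gic]\big)\cong\Ext^i_{R^\syn}\big(\cM(\pic)\otimes\cM(\qic),\cM(\gic)\big)\qquad(i=-1,0,1).
\]
\end{cor}

The groups on the left are those which describe biextensions of $(\pic,\qic)$ by $\gic$ in \cite{Be} Theorem 0.1.

\begin{rem}
For $p=2$ and $R=k$, Breen \cite{Br2} shows that $\Ext^2_\bS(\alpha_2,\GG_m)\neq0$. This group is killed by $2$, so $\Ext^2_\bS(\alpha_2,\mu_2)\neq0$. By Cartier duality, the corresponding group for $F$-gauges is $\Ext^2(\cO/2,\cM)$ with $\uG(\cM)=\alpha_2$. It vanishes because $\RG_\fppf(k,\alpha_2)=0$. Hence for $p=2$ the range in Theorem \ref{mainthm} (c) is optimal, and $\uG:\bM_{[0,1]}\to\cD_{[0,1]}$ is not an equivalence.
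\end{rem}

\section{The $\infty$-category of Lie algebras of class $<p$}

Let $\cC$ be a presentably symmetric monoidal $\Zp$-linear stable $\infty$-category. The relevant examples are $F$-gauges, and complexes of $\Zp$-modules or of presheaves or sheaves of such modules. Consider symmetric sequences $O=(O(r))_{r\ge1}$ of connective complexes of $\Zp$-modules. With the composition product they form a monoidal $\infty$-category, whose algebras are operads. It acts on $\cC$ by
\[
O\circ X=\bigoplus_{r\ge1}\big(O(r)\otimes X^{\otimes r}\big)_{h\Sigma_r}.
\]
Let $\sL$ be the quotient of the Lie operad over $\Zp$ by all operations of arity $\ge p$.

\begin{defn}\label{def:lie}
A \textbf{Lie algebra of class $<p$} in $\cC$ is an algebra over $\sL$. It is said to lie in a full subcategory of $\cC$ if its underlying object does.
\end{defn}

For $X,Y\in\cC$ let $\Mult(X,Y)$ be the symmetric sequence $r\mapsto\tau^{\le0}\RHom(X^{\otimes r},Y)$, so that
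\[
\Map(O\circ X,Y)=\Map(O,\Mult(X,Y)).
\]
We recall two standard consequences (\cite{Lu} \S\S 4.7.1 and 4.7.3).
\begin{itemize}
\item[(L1)] $\Mult(X,X)$ is the endomorphism operad of $X$. The space of $\sL$-algebra structures on $X$ is the space of maps of operads $\sL\to\Mult(X,X)$.
\item[(L2)] If $X$ and $Y$ are $\sL$-algebras, the bar resolution of $X$ expresses the space of algebra maps $X\to Y$ as the totalization of the cosimplicial space $\Map(\sL^{\circ\bullet},\Mult(X,Y))$.
\end{itemize}

\begin{prop}\label{prop:lie}
Let $a\ge0$ and $0\le n\le2p-4$. The functor $\uG$ induces an equivalence from Lie algebras of class $<p$ in $\bM_{[a,a+n]}$ to Lie algebras of class $<p$ in $\cD_{[a,a+n]}$.
\end{prop}

\begin{proof}
The functor $\uG$ is $\Zp$-linear and lax symmetric monoidal. So it sends $\sL$-algebras to $\sL$-algebras, and it induces maps $\Mult(X,Y)\to\Mult(\uG X,\uG Y)$ compatible with composition. For $X,Y\in\bM_{[a,a+n]}$ these maps are isomorphisms by Proposition \ref{prop:complexes} (i). Full faithfulness now follows from (L2). Essential surjectivity follows from Proposition \ref{prop:complexes} (ii) and (L1).
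\end{proof}

\begin{rem}\label{rem:discrete}
If $X$ and $Y$ belong to $\bM$, or to $\cD_{[0,0]}$, then $\Mult(X,Y)$ is concentrated in degree $0$. For $\bM$ this follows from Theorem \ref{mainthm} (c) in negative degrees. By (L1) and (L2), no higher homotopies are involved in these cases. So Definition \ref{def:lie} agrees on $\bM$ with the definition in the Introduction. A Lie algebra of class $<p$ in $\cD_{[0,0]}$ is a commutative finite flat $p$-group with a biadditive Lie bracket of class $<p$.
\end{rem}

\section{Proof of Theorem 0.1 (a)}

Lazard's theorem (\cite{La} Chapitre II) states that $\exp$ is an isomorphism between two categories: that of Lie $\Zp$-algebras of class $<p$, and that of groups of class $<p$ on which $x\mapsto x^\ell$ is bijective for all $\ell$ prime to $p$. It preserves underlying sets, and it turns multiples into powers.

\begin{lem}\label{lem:exponent}
A finite flat $p$-group $G$ over $R$ is killed by a power of $p$.
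\end{lem}

\begin{proof}
The question is local on $R$, so we may embed $G$ in $\mathrm{GL}_d$ by the regular representation, where $d=p^a$ is the order of $G$. Let $B$ be the ring of functions of $G$ and let $g\in G(B)$ be the universal element. The order of each group $G(k)$ divides $p^a$, so $g^{p^a}$ is trivial at every point of $\mathrm{Spec}\,B$. Hence the entries of the matrix $g^{p^a}-1$ generate a nilpotent ideal $J$. By induction on $b$ we have $g^{p^{a+b}}\equiv1$ modulo $(p,J)^bJ$, and this ideal is zero for large $b$.
\end{proof}

\emph{Proof of Theorem \ref{mainthm}} (a). By Proposition \ref{prop:lie} with $a=n=0$ and Remark \ref{rem:discrete}, $\uG$ identifies Lie algebras of class $<p$ in $\bM$ with finite locally free Lie ring schemes of $p$-power order and class $<p$. Applying $\exp$ to functors of points does not change the underlying schemes. So it gives a fully faithful functor from these Lie ring schemes to finite flat $p$-groups of class $<p$. Conversely, let $G$ be such a group. By Lemma \ref{lem:exponent}, Lazard's theorem applies to all the groups $G(T)$, functorially in $T$. It endows the scheme $G$ with a Lie ring structure whose exponential is $G$. \qed

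\medskip

Let now $R$ be $p$-adically complete. By an $F$-gauge over $R$ we mean a compatible system of $F$-gauges over the rings $R/p^jR$. Finite locally free schemes over $R$ are likewise equivalent to compatible systems. So (a) holds over $R$.

\medskip

\emph{Proof of Corollary \ref{maincor}.} Let $G$ have order dividing $p^p$. It is \'etale over $R[1/p]$, and its geometric fibres there are groups of order dividing $p^p$. Such groups have class $<p$. Hence the commutator map of length $p$, from $G^p$ to $G$, is trivial over $R[1/p]$. It is then trivial over $R$, because the ring of functions of $G^p$ has no $p$-torsion. So $G$ has class $<p$, and (a) applies. \qed

\begin{ex}
We make (a) explicit when $R$ is perfectoid, for instance a perfect $\FF_p$-algebra. Let $(A,\varphi)$ be the perfect prism of $R$, and let $\xi$ generate the first step of its Nygaard filtration. An $F$-gauge is a complete graded complex $M^\bullet$ over $A[u,t]/(ut-\xi)$, with a $\varphi$-linear isomorphism between its limits at $+\infty$ and at $-\infty$ (see \cite{Bh}).

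For an object of $\bM$ the $M^i$ are modules. The map $u:M^i\to M^{i+1}$ is bijective for $i\ge0$, and $t:M^i\to M^{i-1}$ is bijective for $i\le-1$. So the gluing is a $\varphi$-linear bijection $\phi:M^0\to M^{-1}$. Put $D=M^{-1}$, $F=\phi u$ and $V=t\phi^{-1}$. One recovers the usual description of $\bM$ (see \cite{MM}): $D$ is a finitely presented $A$-module of projective dimension $\le1$ killed by a power of $p$, with semilinear operators satisfying $VF=\xi$ and $FV=\varphi(\xi)$.

A graded bilinear map on $M^\bullet$ amounts to maps $M^i\times M^j\to M^{i+j}$ for $i,j\in\{-1,0\}$, commuting with $u$ and $t$ in each variable. Identifying $M^{-2}$ with $D$ through $t$, denote by $[\,,\,]$ the component with $i=j=-1$. It determines the mixed components by compatibility with $t$, and the component with $i=j=0$ by compatibility with $\phi$. The remaining conditions are
\[
V[x,y]=[Vx,Vy],\qquad F[x,Vy]=[Fx,y],\qquad F[Vx,y]=[x,Fy].
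\]
Thus finite flat $p$-groups of class $<p$ over $R$ are classified by triples $(D,F,V)$ with an $A$-bilinear Lie bracket of class $<p$ satisfying these identities.
\end{ex}

\section{Homotopical description of Lie algebras of class $<p$}

In this section we work in complexes of $\Zp$-modules. Since $r!$ is invertible for $r<p$, the free $\sL$-algebra on a free module is the ordinary free Lie algebra of class $<p$. The forgetful functor is conservative and preserves sifted colimits. So connective $\sL$-algebras are the same as simplicial Lie $\Zp$-algebras of class $<p$ up to weak equivalence (\cite{Lu} Corollary 4.7.3.18).

Applying $\exp$ in each simplicial degree and taking the classifying space, we get a functor $B\exp$ to pointed connected spaces. The loop space of $B\exp L$ is the underlying space of $L$, so $\pi_{i+1}(B\exp L)=\h_i(L)$. The functor $B\exp$ has a left adjoint $\lambda$. For a pointed space $Y$, $\lambda(\Sigma Y)$ is the free $\sL$-algebra on the reduced chains of $Y$.

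Let $\mathbf{Lie}_{m,n}$ be the $\infty$-category of $\sL$-algebras with $\h_i=0$ outside $[m,m+n]$. Let $\mathbf{Top}_{m,n}$ be the $\infty$-category of pointed $m$-connected $(m+n+1)$-truncated spaces whose homotopy groups are $\Zp$-modules.

\begin{prop}\label{prop:spaces}
If $m\ge1$ and $0\le n<\min\{m(p-1),2p-3\}$, then $B\exp:\mathbf{Lie}_{m,n}\to\mathbf{Top}_{m,n}$ is an equivalence.
\end{prop}

\begin{proof}
We claim that for every pointed $m$-connected space $X$, the unit $X\to B\exp\lambda X$ induces isomorphisms
\begin{equation}\label{eq:unit}
\pi_{i+1}(X)\otimes\Zp\longrightarrow\h_i(\lambda X)\qquad(i\le m+n).
\end{equation}
Granting this, the functor of the Proposition has the left adjoint $\tau_{\le m+n}\lambda$, and the unit of this adjunction is an isomorphism. The functor is also conservative, hence an equivalence.

I) \emph{Wedges of spheres.} Let $X=\Sigma Y$, where the simplicial set $Y$ is a finite wedge of $m$-spheres. Then $\Omega X$ is modelled by Milnor's free simplicial group $\Pi$ on $Y$. Let $E$ be the reduced free simplicial $\Zp$-module on $Y$. Let $U=\bigoplus_{0\le r<p}E^{\otimes r}$ be the truncated tensor algebra, formed in each simplicial degree. Then $\lambda X$ is the Lie subalgebra $L$ of $U$ generated by $E$, and the unit is the homomorphism $\Pi\to\exp L$ which is the identity on $Y$.

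The graded ring $\pi_*U$ is the truncated tensor algebra on $\pi_mE$. The Dynkin idempotents are defined over $\Zp$ in lengths $r<p$, and $L$ is their image. So $\pi_*L$ is the direct summand of $\pi_*U$ spanned by the iterated graded commutators of elements of $\pi_mE$.

The truncated exponential $e(x)=\sum_{j<p}x^j/j!$ is a homomorphism $\exp L\to U^\times$. For $j\ge2$ the map $x\mapsto x^j$ factors through the diagonal $L\to L^{\wedge j}$, so it is zero on $\pi_i$ for $i>0$. Hence $e-1$ induces the inclusion $\pi_*L\subset\pi_*U$. The homomorphism $\Pi\to U^\times$ extends to a map of simplicial rings $\Zp[\Pi]\to U$. It follows that the composite $\pi_*\Pi\to\pi_*L\subset\pi_*U$ is the Hurewicz map of $\Pi$ followed by a ring homomorphism. The Hurewicz map sends Samelson products to graded commutators, up to sign (\cite{Wh} Chapter X). Therefore (\ref{eq:unit}) is surjective.

By Hilton's theorem (\cite{Wh} Chapter XI), $\pi_{i+1}(X)$ is a finite sum of groups $\pi_{i+1}(S^{mw+1})$ with $w\ge1$. We have $i-mw\le n<2p-3$, so these groups have no $p$-torsion \cite{Se}. The source of (\ref{eq:unit}) is thus a free $\Zp$-module of finite rank. Rationally, $\pi_*\Pi$ is the free graded Lie algebra on $\pi_mE$ (see \cite{Qu}). In degrees $i\le m+n<mp$ only brackets of length $<p$ occur. So the two sides of (\ref{eq:unit}) have the same rank, and the map is bijective.

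II) \emph{General case.} Pointed $m$-connected spaces are generated under sifted colimits by the finite wedges of $(m+1)$-spheres, and on them $\Omega^{m+1}$ preserves sifted colimits (\cite{Lu} \S5.2.6). In particular $\lambda X$ has no homology below degree $m$. The claim says that the natural map
\[
\Omega^{m+1}X_{(p)}\longrightarrow\Omega^{m+1}B\exp\lambda X
\]
becomes an equivalence after $n$-truncation. Both sides preserve sifted colimits in $X$, and the maps inverted by $n$-truncation are stable under colimits. So the claim follows from I).
\end{proof}

\section{Proof of Theorem 0.1 (b)}

Applying Proposition \ref{prop:spaces} over each object of $\bS$, we get an equivalence
\begin{equation}\label{eq:presheaves}
B\exp:\mathrm{Fun}(\bS^{\mathrm{op}},\mathbf{Lie}_{m,n})\longrightarrow\mathrm{Fun}(\bS^{\mathrm{op}},\mathbf{Top}_{m,n})
\end{equation}
which identifies the presheaf $\h_i$ with the presheaf $\pi_{i+1}$. On either side, call a map a \textbf{local equivalence} if it induces isomorphisms on the associated sheaves. Then (\ref{eq:presheaves}) matches the local equivalences, so it induces an equivalence between the two localizations. We now identify these.

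On the left, sheafification is symmetric monoidal. It sends our presheaves to the $\sL$-algebras $K$ in complexes of sheaves of $\Zp$-modules with $\h_i(K)=0$ outside $[m,m+n]$. It has the right adjoint
\[
K\longmapsto\big(T\mapsto\tau_{\ge m}\RG(T,K)\big).
\]
The truncation is again an $\sL$-algebra, because $m$-connective complexes are stable under $\sL\circ-$. The counit of this adjunction is an isomorphism. So these algebras $K$ form the localization of the left side.

On the right, sheafification sends our presheaves to the pointed $m$-connected $(m+n+1)$-stacks $\cX$ whose homotopy sheaves are $\Zp$-modules. For such a stack and $\ell$ prime to $p$, the $\ell$-th power map of $\Omega^{m+1}\cX$ is an equivalence. Hence the $m$-connected cover of each space $\cX(T)$ belongs to $\mathbf{Top}_{m,n}$. Taking these covers defines a right adjoint to sheafification, again with invertible counit. So these stacks form the localization of the right side.

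We obtain an equivalence $K\mapsto\cX$ with $\pi_{i+1}(\cX)=\h_i(K)$. It restricts to an equivalence between Lie algebras of class $<p$ in $\cD_{[m,m+n]}$ and the stacks whose homotopy sheaves are finite flat $p$-groups. Since $n\le2p-4$, Proposition \ref{prop:lie} identifies the former with Lie algebras of class $<p$ in $\bM_{[m,m+n]}$. This proves (b). The stack attached to $\fg$ is the sheafification of
\[
T\longmapsto B\exp\big(\tau_{\ge m}\RG(T^\syn,\fg)\big).
\]
\qed

\end{document}
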